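# Finite time blow-up of smooth solutions to the FENE dumbbell model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the finite extensible nonlinear elastic (FENE) dumbbell model can lose regularity in finite time from $C^\infty$ periodic data, with no external force. This holds for the incompressible model when $d\ge3$ and for the compressible model when $d\ge2$, for every spring constant and adiabatic exponent, provided that the solvent viscosity is small. The data have constant density and arbitrarily small energy. The proof rests on a self-similar solution of a hysteresis system that describes dumbbells in fast flows.

## 1. Introduction

We consider the compressible FENE dumbbell model [2, 13] on the torus $\mathbb T^d$:

$$
\begin{cases}
\varrho_t+\operatorname{div}(\varrho u)=0,\\
(\varrho u)_t+\operatorname{div}(\varrho u\otimes u)-\mu\Delta u-(\mu+\mu')\nabla\operatorname{div}u+\nabla\varrho^\gamma=\operatorname{div}\tau,\\
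\psi_t+u\cdot\nabla\psi=\operatorname{div}_R[-\nabla u\,R\psi+\nabla_R\psi+\nabla_R\mathcal U\,\psi],\\
\tau=\int_BR\otimes\nabla_R\mathcal U\,\psi\,dR.
\end{cases}\tag{1.1}
$$

Here $\varrho$ is the density, $u$ is the velocity, and $\psi(t,x,\cdot)$ is the probability density of the elongation $R$ in the unit ball $B$, with zero flux on $\partial B$. The potential is $\mathcal U=-k\log(1-|R|^2)$. We assume $k>0$, $\gamma\ge1$, $\mu>0$ and $2\mu+\mu'>0$. In the incompressible model the first two equations are replaced by

$$u_t+u\cdot\nabla u-\mu\Delta u+\nabla p=\operatorname{div}\tau,\qquad\operatorname{div}u=0.\tag{1.2}$$

The equilibrium is the probability density $\psi_\infty\propto(1-|R|^2)^k$. We write $f=\psi/\psi_\infty$ and $\mathcal L^2=L^2(\psi_\infty dR)$. A solution is *smooth* on $[0,T]$ if $\varrho>0$ and, for every $l$,
$$\varrho,u\in C([0,T];H^l),\qquad f\in C([0,T];H^l(\mathcal L^2)),\qquad\nabla_Rf\in L^2(0,T;H^l(\mathcal L^2)).$$

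For the incompressible model, local solutions were constructed in [7, 16, 25]. Global smooth solutions exist near equilibrium [16], and for all data in the two-dimensional co-rotation model [11, 16]. Masmoudi [17] obtained global weak solutions. For (1.1), Z. Luo, W. Luo and Z. Yin [13, 14] proved global existence and optimal decay near equilibrium in $\mathbb R^d$. Z. Luo, Z. Meng and Z. Yin [15] allowed data that are large in $H^2$ but small in $H^1$. They record global existence for general large data as an open problem.

### 1.1. Short review of singularity formation

Smooth solutions of the compressible Navier–Stokes equations can break down in the presence of vacuum [23], and can implode in three dimensions [18]. For the incompressible equations, blow-up with a smooth force was announced in [20]; see also [10]. We know of no earlier unforced singularity from smooth data for the incompressible FENE model.

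Our mechanism is closer to the failure of De Giorgi's theorem for parabolic systems. Mooney [19] found unbounded self-similar solutions of linear systems in dimension at least two. Auscher, Egert and Kosmala [1] recently found singular solutions in dimension one. In these examples the coefficients are chosen freely. Here they must be produced by the Fokker–Planck equation from smooth data.

### 1.2. Main results

**Theorem 1.1 (Incompressible model).** *Let $d\ge3$. There is $\mu_0>0$ such that the following holds for all $0<\mu<\mu_0$, $k>0$ and $\epsilon_0>0$. There exist a divergence-free $u_0\in C^\infty(\mathbb T^d)$ and a positive $f_0\in C^\infty(\mathbb T^d\times\overline B)$ with*
$$\int_Bf_0\psi_\infty dR=1,\qquad\|u_0\|_{L^2}^2+\iint\psi_\infty f_0\log f_0\,dRdx\le\epsilon_0,$$
*whose smooth solution has lifespan $T^*\le\epsilon_0$, and*
$$\int_0^{T^*}\|\nabla u\|_{L^\infty}^2dt=\infty.$$

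**Theorem 1.2 (Compressible model).** *Let $d\ge2$ and fix $\nu=2+\mu'/\mu>0$. There is $\mu_0(\nu)>0$ such that the same conclusion holds for (1.1), for all $0<\mu<\mu_0(\nu)$, $k>0$ and $\gamma\ge1$. Here $\varrho_0\equiv1$, and $u_0$ need not be divergence-free.*

**Remark 1.3.** The solutions depend on one space variable and have two velocity components. In Theorem 1.1 one has $u\cdot\nabla u=0$, so without the polymers $u$ would solve the heat equation.

**Remark 1.4.** We exhibit a finite-dimensional family of data and show that not all of its solutions stay smooth. We do not prove that the first singularity is self-similar or stable. The constant $\mu_0$ is very small. The whole space and the two-dimensional incompressible model are not covered.

The idea is as follows. In a fast flow a dumbbell acts like a string: it resists stretching when taut and exerts no force when slack. The viscous character of fully stretched polymers is classical [22]. The effective viscosity is therefore a matrix that depends on the history of the flow. We find a flow in which two fronts of tightening strings close in on a thin slab and accelerate it. Its velocity grows like $|t|^{-\lambda}$ as $t\uparrow0$. The remaining strain $|t|^{1/2-\lambda}$ dominates the Brownian displacement $|t|^{1/2}$, so the string picture persists up to the singular time.

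Section 2 collects preliminaries and introduces the limit system. Section 3 constructs its self-similar solution. Section 4 removes the neutral modes of the linearization. Section 5 returns to the FENE model and concludes by a degree argument of the kind used in [3].

## 2. Preliminaries

### 2.1. Planar flows

Define $\iota:\mathbb R^2\to\mathbb R^d$ by $\iota(a,b)=ae_1+be_2$ in the incompressible case, and by $\iota(a,b)=ae_1+be_d$ in the compressible case. In the first case put $\nu=1$.

We take $u=\iota v$ and $\varrho_0=1$. All data depend only on $x_d$, and $\psi$ is even in each unused coordinate of $R$. Let $z$ be the initial value of $x_d$ along a particle path, and let $J=1/\varrho$. In the variables $(t,z)$ the transport terms disappear, $\nabla u=\iota V\otimes e_d$ with $V=v_z/J$, and

$$v_t=\sigma_z,\qquad\sigma=SV+\iota^T(\tau-J^{-\gamma}\mathrm{Id})e_d,\qquad S=\mu\operatorname{diag}(1,\nu).\tag{2.1}$$

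In the incompressible case $J\equiv1$ and $p=\tau_{dd}$. In the compressible case $J_t=\partial_zv_2$.

**Lemma 2.1.** *Smooth planar data have a unique maximal smooth solution. It depends continuously on the data on compact subintervals of its lifespan. If $T^*<\infty$, then $\int_0^{T^*}\|V\|_{L^\infty}^2dt=\infty$.*

*Proof.* This is the energy method of [13, 16], and we recall the estimate. A bound on $\int\|V\|_\infty^2dt$ controls $J^{\pm1}$ and $\|f\|_{L^\infty(\mathcal L^2)}$. With $\|\cdot\|_l$ denoting $H^l_z$ norms, Moser's inequalities then give
$$\tfrac d{dt}\|f\|_l^2+\|\nabla_Rf\|_l^2\le C\|V\|_\infty^2\|f\|_l^2+C\|V\|_l^2,$$
$$\tfrac d{dt}\|(v,J)\|_l^2+c\|V\|_l^2\le C\|\tau\|_l^2+C(1+\|V\|_\infty^2)\|J\|_l^2.$$
These close because $|\tau|^2\le\eta\|\nabla_Rf\|_{\mathcal L^2}^2+C_\eta\|f\|_{\mathcal L^2}^2$ for every $\eta>0$ [16]. Differences of solutions are estimated in the same way. ∎

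Put $\mathcal H=\int_B\psi\log f$ and $\mathcal I=\int_B\psi|\nabla_R\log f|^2$. Then

$$\mathcal H_t+\mathcal I=(\tau-\mathrm{Id}):\nabla u,\qquad|\tau-\mathrm{Id}|^2\le\mathcal I,\qquad0\le\mathcal H\le C\log(2+\mathcal I).\tag{2.2}$$

The second relation follows from $\tau-\mathrm{Id}=\int R\otimes\nabla_Rf\,\psi_\infty$. For the third, apply Jensen's inequality and the embedding $H^1(\psi_\infty)\subset L^q(\psi_\infty)$, valid for some $q>2$ [21], to $\sqrt f$.

For fixed $z$, $\psi$ is the law of a process in $\overline B$ satisfying

$$dR=\nabla u\,R\,dt-R\,d\ell+\sqrt2\,dW,\qquad d\ell=\frac{2k\,dt}{1-|R|^2},\qquad\tau\,dt=\mathbb E[R\otimes R\,d\ell].\tag{2.3}$$

See [6, 7]. For every $k>0$ it is obtained by Girsanov's theorem from the diffusion with Dirichlet form $\int|\nabla_Rf|^2\psi_\infty$. There is no boundary local time, since $\psi_\infty$ vanishes on $\partial B$.

### 2.2. The limit system

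Let $N$ be a matrix with columns $N_1,\dots,N_n\in\mathbb R^2$. Given a continuous input $\Pi(t)\in\mathbb R^2$ and an initial value of $g$, consider

$$d\Pi=S\,dE+N\,dm,\qquad dg=dm-N^TdE,\qquad g_j\ge0,\quad dm_j\ge0,\quad g_j\,dm_j=0.\tag{2.4}$$

Here $\Pi$ is the time integral of the stress and $E$ is the strain. The $j$-th family of dumbbells has tension $\dot m_j$, and $g_j$ is its gap to full extension. The *limit system* consists of (2.4) for each $z$, together with

$$E_t=\Pi_{zz}.\tag{2.5}$$

Its velocity is $v=\Pi_z$.

Eliminating $E$ gives $dg=K\,dm-N^TS^{-1}d\Pi$, where $K=\mathrm{Id}+N^TS^{-1}N$. Thus (2.4) is a Skorokhod problem in the orthant, with normal reflection for the norm $|x|_*^2=x\cdot K^{-1}x$.

**Lemma 2.2.** *Problem (2.4) is uniquely solvable. Let primes denote a second solution on the same interval $[t_0,t_1]$.*

*(a) $\sup|g-g'|+\operatorname{osc}(m-m')\le C\big(|g-g'|(t_0)+\operatorname{osc}(\Pi-\Pi')\big)$.*

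*(b) $\operatorname{osc}m\le C|N|\operatorname{osc}\Pi$, where $C$ depends only on $S$ and $n$.*

*(c) If $\Pi=\Pi'$, $g'\equiv0$ and all $\dot m_j'\ge c>0$, then $g$ vanishes after a time $C|g(t_0)|/c$.*

*(d) There is $q<1$ such that, if $\Pi=\Pi'$ and each $g_j$ and each $g_j'$ has a zero, then $|g-g'|_*(t_1)\le q|g-g'|_*(t_0)$.*

*Proof.* Solvability and (a) are the known theorem that normal reflection in a convex polyhedron is Lipschitz in the uniform norm [5, 9].

For (b), let $m$ and $\Pi$ vanish at $t_0$. Then $0=\int g\cdot dm\ge\frac12|m|^2-C|N||m|\sup|\Pi|$.

If $\Pi=\Pi'$, put $x=g-g'$ and $w=K^{-1}x$. Then $dw=dm-dm'$ and
$$\tfrac12d|x|_*^2=-\sum|x_j||dw_j|.$$
This gives (c).

For (d), normalize $|x(t_0)|_*=1$ and fix a large $C_1$. By the pigeonhole principle there are $\eta\in[\eta_0(C_1),1]$ and a nonempty set $\mathcal B$ such that initially $|x_j|\ge C_1\eta$ on $\mathcal B$ and $|x_j|\le\eta$ off $\mathcal B$. Suppose that $|x|_*^2$ loses less than $\eta^3$. As long as $|x_j|\ge\eta$ on $\mathcal B$, the vector $w_{\mathcal B}$ moves by $O(\eta^2)$.

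Completing the square writes $|x|_*^2$ as a positive form in $w_{\mathcal B}$ plus a positive form in $x_{\mathcal B^c}$. Hence $x_{\mathcal B^c}=O(\eta)$, and $x$ moves by $O(\eta)$, with constants independent of $C_1$. So $x_j$ never vanishes for $j\in\mathcal B$. But the hypothesis forces each $x_j$ to vanish. ∎

## 3. A self-similar solution of the limit system

From now on the singular time is $0$. We put
$$y=z/\sqrt{-t},\qquad\rho=\max(\sqrt{-t},|z|),\qquad\kappa=1-2\lambda.$$
The vectors $N_j$ have positive second components, and their set is invariant under $(a,b)\mapsto(-a,b)$. All flows are symmetric: $v_1$ and $\Pi_2$ are even in $z$, while $v_2$ and $\Pi_1$ are odd.

**Definition 3.1.** A *profile* consists of $\lambda\in(0,\frac18)$, a bounded symmetric velocity $U(y)$ with $U_1(0)=1$, and *events* $0<y_1<\dots<y_p$. Between events each index is either taut or slack, and all are taut on $(0,y_1)$. We require the following for $y\ge0$.

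1. With $A=S+\sum_{\rm taut}N_j\otimes N_j$, the functions $U$ and $\Sigma=AU'$ are continuous, and
$$\Sigma'=\lambda U+\tfrac y2U'.\tag{3.1}$$
2. There are continuous functions $G_j$. Where $j$ is taut, $G_j=0$ and $N_j\cdot U'>0$. Where $j$ is slack, $G_j>0$ and $G_j'=-2y^{2\lambda-2}N_j\cdot U'$.
3. Each event is a release or a catch. At a *release*, one index becomes slack, at a simple zero of $N_j\cdot U'$. At a *catch*, one index becomes taut, with $N_j\cdot U'(y_i-)>0$. Any index $l$ that becomes slack at a catch has $N_l\cdot U'(y_i+)<0$ and stays slack.
4. Except for the zeros prescribed in 3, the inequalities in 2 remain strict at all endpoints. At infinity this refers to $G_j$ and $y^{1+2\lambda}N_j\cdot U'$.

A profile gives a solution of the limit system on $\{t\le0\}\setminus\{0\}$:
$$v_*=(-t)^{-\lambda}U,\qquad\Pi_*=\tfrac2\kappa(-t)^{\kappa/2}\big(\tfrac y2U-\Sigma\big),\qquad g_{*j}=z^\kappa G_j\quad(z>0).$$

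Along an eigenvector of $A$ with eigenvalue $D$, equation (3.1) has the solutions $\chi(y/\sqrt D)$ and $\varphi(y/\sqrt D)$, where
$$\chi(x)=\frac1{\Gamma(2\lambda)}\int_0^\infty r^{2\lambda-1}e^{-r^2-xr}dr,\qquad\varphi(x)=\chi(x)\int_0^xe^{r^2/4}\chi^{-2}dr.$$
Uniformly for small $\lambda$, we have $-\chi'\asymp\lambda(1+x)^{-1-2\lambda}$, and $\varphi'/\varphi=\frac x2+O(1/x)$ for large $x$. As $\lambda\to0$, locally uniformly,
$$\chi\to1,\qquad-\chi'/\lambda\to e^{x^2/4}\int_x^\infty e^{-r^2/4}dr.\tag{3.2}$$

We shoot from the origin through the successive zones, as in [4]. Solve (3.1) with $U(0)=(q_1,0)$ and $U'(0)=(0,q_2)$, keeping the same sequence of events. Near a profile, the events depend analytically on $(q_1,q_2,\lambda)$. Let $\mathcal W\in\mathbb R^2$ be the coefficients of $\varphi$ in the last interval. The profile is *nondegenerate* if $\partial\mathcal W/\partial(q_2,\lambda)$ is invertible.

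Section 4 uses three further properties.

- **(P1)** $U_1''(0)>0$ and $\lim_{y\to\infty}y^{1+2\lambda}U_1'<0$. The function $U_1'$ has exactly one positive zero $y^a$. It is simple, it is not an event, and $U_2'(y^a)\ne0$.
- **(P2)** $G_0(y):=2\int_0^yr^{2\lambda-2}U_1'dr$ vanishes at some $y^b>y_p$.
- **(P3)** $A_{22}(0)\ne3A_{11}(0)$, and $A(\infty)$ is not diagonal.

**Proposition 3.2.** *Let $\nu>0$. For some $\varepsilon>0$ and $S=\varepsilon\operatorname{diag}(1,\nu)$, there is a family of four vectors with a nondegenerate profile satisfying (P1)–(P3), and with $\lambda$ irrational.*

*Proof.* Put $s=\nu+2$ and $\varsigma=2/(s-1)$. For small $\alpha>0$ and a constant $L>0$ chosen below, set
$$\vartheta=\alpha^{2s/(s-1)},\qquad\varepsilon=e^{-L/\vartheta^3},\qquad\beta=e^{-1/\varepsilon}.$$
The four vectors are
$$a^\pm=(\pm1,\beta),\qquad b^\pm=\sqrt{2\varepsilon}\,(\pm\alpha,1).$$
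We seek the following pattern.

| interval | $(0,y_1)$ | $(y_1,y_2)$ | $(y_2,y_3)$ | $(y_3,y_4)$ | $(y_4,y_5)$ | $(y_5,\infty)$ |
|---|---|---|---|---|---|---|
| taut | all | $a^+,b^\pm$ | $a^+,b^+$ | $b^+$ | $b^-$ | $a^-,b^-$ |

The unknowns are three numbers $\hat\lambda,\hat y,\hat q$ of order one, defined by
$$\lambda=\vartheta^3\hat\lambda,\qquad y_3=\vartheta\hat y,\qquad q_2=\alpha\lambda\sqrt\varepsilon\,\hat q.$$
Limits are taken as $\alpha\to0$. We call an error *negligible* if it is $O(\varepsilon^c)$ for some $c>0$; such errors absorb every power of $\alpha$. All quantities below are analytic in the unknowns, and the expansions hold on a small fixed complex neighbourhood of their limiting values. By Cauchy's estimates they hold in $C^1$.

*Step 1: the centre.* On $(0,y_1)$ the matrix $A$ is diagonal and $A_{11}=2+O(\varepsilon)$. Hence $y_1=(2+o(1))\beta q_2/\lambda$, and $y_1^{2\lambda}$ is negligible. On $(y_1,y_2)$,
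$$U_1'=(1+o(1))\lambda(y-y_1/2),\qquad-a^-\cdot U'=(1+o(1))\lambda(y-y_1).$$
Write $U_2'=\alpha\lambda\sqrt\varepsilon\,p(x)$ with $x=y/\sqrt\varepsilon$. In the limit, $(s+2)p'=xp/2$, and $b^-$ is released where $p(x_2)=x_2$.

On $(y_2,y_3)$ the eigenvalues of $A$ are $1+O(\varepsilon)$ and $D=s\varepsilon(1+O(\varepsilon))$. Up to relative errors $O(\varepsilon)$, the eigenvectors are $e=(1,2\alpha\varepsilon)$ and $e'=(-2\alpha\varepsilon,1)$. There
$$U\cdot e=1+o(1),\qquad U'\cdot e=(1+o(1))\lambda y,\qquad U\cdot e'=\alpha\varepsilon\,(k_0\chi+\lambda k_1\varphi)(y/\sqrt D).$$
Matching at $y_2$ and using (3.2), we get $k_0=-2+o(1)$ and
$$k_1=\sqrt s\,e^{-x_2^2/4s}\big(x_2-p_\infty(x_2)\big)+o(1),\qquad p_\infty(x)=\frac2se^{x^2/4s}\int_x^\infty e^{-r^2/4s}dr.$$
The function $p_\infty$ is decreasing and less than $4/x$, so it has a unique fixed point $x_*<2$. Near $x_2=x_*$ we have $p'(x_2)<1$. Thus the release is transversal, and $x_2$ is a local coordinate equivalent to $\hat q$.

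The condition $a^+\cdot U'(y_3)=0$ prescribes a positive negligible value of $k_1$. This is our first equation, and its limit is
$$x_2=p_\infty(x_2).\tag{3.3}$$
We use the prescribed value of $k_1$ in what follows. Then
$$\Sigma(y_3)=P\big(1,\tfrac s{2\alpha}\big)+\text{negligible},\qquad P=(1+o(1))\lambda y_3.$$
Integrating the equations for the gaps gives
$$G_{a^-}(y_3)=1+o(1),\qquad G_{b^-}(y_3)=\alpha\sqrt{2\varepsilon}\,\big(1-e^{-L\hat\lambda}+o(1)\big).$$
Indeed, $y_3^{2\lambda}\to1$ and $y_2^{2\lambda}\to e^{-L\hat\lambda}$. The $\chi$ and $\varphi$ terms contribute $O(\lambda)$ and $O(\vartheta/\alpha^2)$ to the last bracket.

*Step 2: the front.* Put $Q=y_3^3/4$, and define $\xi$ by
$$d\xi=\frac{y_3}{2\varepsilon}\,dy,\qquad e^{\xi_3}=\frac P{(s-1)Q}.$$
On a $\xi$-interval of length $O(|\log\alpha|)$ we have, up to negligible errors,
$$\Sigma_\xi=\varepsilon A^{-1}\Sigma,\qquad d\Sigma=\tfrac{y_3}2\,dU,\qquad dG_j=-y_3^{2\lambda}Q^{-1}N_j\cdot d\Sigma.$$
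Here
$$A/\varepsilon=\begin{pmatrix}1+2\alpha^2&\pm2\alpha\\\pm2\alpha&s\end{pmatrix},$$
with the upper sign before $y_4$. To relative order $\alpha^2$, its eigenvalues are $1$ and $s$, with eigenvectors $(1,\mp\varsigma\alpha)$ and $(\pm\varsigma\alpha,1)$. The coefficients of $\Sigma(y_3)$ in this basis are asymptotic to $-P/(s-1)$ and $Ps/(2\alpha)$. Hence, for bounded $\xi$,
$$\Sigma_1=-Q(e^\xi+o(1)),\qquad\Sigma_2=\alpha Q(\Theta+o(1)).$$
Before $y_4$,
$$\Theta=\varsigma(Ze^{\xi/s}+e^\xi),\qquad Z=c_s(\hat\lambda/\hat y^2)^{1-1/s},$$
with a constant $c_s>0$. In the limit, the gap of $b^-$ closes transversally at the point $\xi_4$ given by
$$e^{\xi_4}+\Theta(\xi_4)=1-e^{-L\hat\lambda}.\tag{3.4}$$
Put $\zeta=e^{(1-1/s)\xi_4}$. After $y_4$, continuity gives
$$\Theta=\varsigma\big((Z+2\zeta)e^{\xi/s}-e^\xi\big).$$
The gap of $a^-$ is $1-e^\xi+o(1)$, so it closes at $\xi_5=o(1)$.

*Step 3: the conditions at infinity.* On the last interval the eigenvalues of $A$ are again close to $1$ and $s\varepsilon$. Its eigenvectors differ negligibly from the axes. Boundedness means that
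$$\Sigma=\sqrt D\,(\chi'/\chi)(y_5/\sqrt D)\,U$$
at $y_5$ in each eigendirection. Since $U_1(y_5)\to1$, these two equations have the limits
$$\hat y^3=4\sqrt\pi\,\hat\lambda,\qquad Z+2\zeta=1.\tag{3.5}$$

Under (3.5), $Z$ is a positive multiple of $\hat\lambda^{(s-1)/3s}$, and $\xi_4$ decreases with $\hat\lambda$. Equation (3.4) becomes
$$\Phi(\xi_4)=1-e^{-L\hat\lambda},\qquad\Phi(\xi)=\varsigma e^{\xi/s}+(1-\varsigma)e^\xi.\tag{3.6}$$
For $\xi\le0$ we have $\Phi'\ge(1-2/s)e^\xi>0$, and $\Phi(0)=1$.

Fix $\zeta$ slightly above $\zeta_0:=\varsigma/(s(1+\varsigma))<\frac12$. This determines $\xi_4<0$, $Z>0$, $\hat\lambda$ and $\hat y$. Choose $L$ so that (3.6) holds. The two sides of (3.6) have $\hat\lambda$-derivatives of opposite signs. Hence (3.3) and (3.5) have a nondegenerate solution.

This solution persists for small $\alpha$. Since the release condition determines $y_3$ transversally, $\partial\mathcal W/\partial(q_2,\lambda)$ is invertible. The exponent $\lambda$ is continuous in $\alpha$ and tends to $0$, so we may take it irrational.

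*Step 4: the signs.* On $(y_2,y_3)$, both $U'\cdot e$ and $U'\cdot e'$ are positive. The $\varphi$ term increases at the rate $y/2D$ and matters only near $y_3$. Thus $b^+\cdot U'>0$, and $a^+\cdot U'$ has its first zero at $y_3$, where it is simple. Likewise $U_1'$ has a simple zero just before $y_3$. The gaps are positive by Step 1, because $x>p_\infty(x)$ for $x>x_*$.

In the front $U_1'<0$, and $b^\pm\cdot U'$ has the sign of $\Theta'\mp e^\xi$. The function $\Theta'+e^\xi$ is positive throughout. With $X=e^{(1-1/s)\xi}$,
$$e^{-\xi/s}(\Theta'-e^\xi)=\begin{cases}\varsigma(1-2\zeta)/s+(\varsigma-1)X,&0\le X<\zeta,\\ \varsigma/s-(1+\varsigma)X,&\zeta<X\le1.\end{cases}$$
The second line is negative because $\zeta>\zeta_0$. At $X=\zeta$ the first line exceeds the second by $2\varsigma\zeta(1-1/s)$. So the first line is positive on $[0,\zeta]$ if $\zeta$ is close to $\zeta_0$.

The quantity $U_2-2\Sigma_2/y_3$ is negligible at $y_3$, and it changes negligibly across the front. Hence $U_2(y_5)$ is negligible. By the bounds on $\chi'$, the direction of $U'$ is then negligibly close to $(-1,0)$ on $[y_5,\infty]$. This gives the remaining signs and (P1).

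Since $G_{a^-}(y_5)=0$,
$$G_0(y_5)=2\int_0^{y_1}y^{2\lambda-2}U_1'dy+2\beta\int_{y_1}^{y_5}y^{2\lambda-2}U_2'dy=(\tfrac12+o(1))y_1^{2\lambda}.$$
After $y_5$, the function $G_0$ decreases by at least $c\lambda$. This proves (P2). Property (P3) is immediate. ∎

## 4. The linearized problem

The $i$-th event occurs at time $t_i(z)=-z^2/y_i^2$. The first variations $h$ of $\Pi$ and $w$ of $E$ satisfy

$$w_t=h_{zz},\qquad dw=A^{-1}dh-\sum_{\text{catches }i}\theta_i\,[\partial_zv_*]\,\delta_{t_i}.\tag{4.1}$$

Brackets denote jumps in time, and $\theta_i$ is the delay of the catch. If the caught index $j$ was released at $t_l$, then
$$\theta_i\,N_j\cdot\partial_zv_*(t_i-)=-\int_{(t_l,t_i)}N_j\cdot dw.$$
Thus $\theta_i(z)$ is a linear combination of values of $h$ at events. In particular (4.1) makes sense for continuous $h$.

### 4.1. A regularity lemma

**Lemma 4.1.** *Let $b(y)$ be a bounded, uniformly positive symmetric matrix. Let $h,\eta$ be bounded functions with bounded support in $\{s\le s_1\}\times\mathbb R$, and suppose that*
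$$\partial_s(bh+\eta)-h_{yy}=f_0+\partial_yf_1.$$
*Assume that $f_0(s)$ is bounded as a measure and $f_1(s)$ is bounded in $L^2$. Then $h=h^1+h^2$, where $h^1$ has a Hölder bound depending only on $b$, the support and these bounds. The mollification $\bar h^2$ of $h^2$, backward in $s$ at scale $\epsilon$, satisfies*
$$|\bar h^2(s,y)|\le C\int(\epsilon+|s-s'|)^{-3/2}\|\eta(s')\|_{L^1}ds'.$$

*Proof.* The operator $b^{-1}\partial_y^2$ is self-adjoint on $L^2(b\,dy)$. Let $T_s$ be its semigroup. The spectral theorem, the inequality $\|h\|_\infty^2\le2\|h\|_2\|h'\|_2$ and duality give
$$\|\partial_s^iT_s\|_{L^1\to L^\infty}\le Cs^{-1/2-i}.$$
For bounded $s$, they also bound $\partial_s^iT_sb^{-1}(f_0+\partial_yf_1)$ by $Cs^{-3/4-i}$ in $L^\infty$ and by $Cs^{-1-i}$ in $H^1$. Now use Duhamel's formula, and let $h^2$ be the contribution of $-\partial_s\eta$. ∎

On each side of an event curve, $w-A^{-1}h$ is a bounded function of $z$. With $s=-\log(-t)$, equation (4.1) reads $w_s+\frac y2w_y=h_{yy}$. After a cut-off, Lemma 4.1 applies with $b=A^{-1}$ and $\eta=0$. Away from these curves, (4.1) is a heat system with constant coefficients. Hence *locally bounded families of solutions of (4.1) are locally uniformly Hölder continuous*, up to the final time.

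### 4.2. Removal of the neutral modes

For $h=(-t)^{1/2-\Lambda}H(y)$, equation (4.1) becomes
$$AH''=(\Lambda-\tfrac12)H+\tfrac y2H',\quad\text{equivalently}\quad2y^{2\Lambda-2}H''=(y^{2\Lambda-1}A^{-1}H)',\tag{4.2}$$
between events. The function $H$ is continuous, and $H'$ jumps only at catches:
$$[H']=\frac{[U']}{N_j\cdot U'(y_i-)}\int_{(y_l,y_i)}(y/y_i)^{2\Lambda-2}N_j\cdot dH'.\tag{4.3}$$

Let $(D_i,\mathbf e_i)$ be the eigenpairs of $A(\infty)$. Let $\chi_i\sim y^{1-2\Lambda}$ solve the corresponding scalar equation. Define the analytic $2\times2$ matrix $\mathcal E(\Lambda)$ that maps $(H_1'(0),H_2(0))$ to the constants
$$e^{-y^2/4D_i}(H'\chi_i-H\chi_i')\cdot\mathbf e_i,\qquad y>y_p.$$
Its kernel corresponds to the solutions of polynomial growth.

Differentiating the shooting solutions in $q_1,q_2$ gives all solutions with $\Lambda=\lambda$. Differentiating in $\lambda$ gives $-\log(-t)\Pi_*$ plus a homogeneous term. Nondegeneracy therefore implies:

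**(N)** *A solution $(-t)^{\kappa/2}\big(H^0(y)+H^1(y)\log(-t)\big)$ with $H^0,H^1$ of polynomial growth is a multiple of $\Pi_*$.*

In particular, $\lambda$ is a simple zero of $\det\mathcal E$.

**Proposition 4.2.** *There is a finite family of vectors with a nondegenerate profile for which $\lambda$ is the only zero of $\det\mathcal E$ on the line $\operatorname{Re}\Lambda=\lambda$.*

*Proof. Step 1: finiteness.* On this line, (4.2) and (4.3) give $|[H']|\le C\max_l|H(y_l)|$. Let $H$ have polynomial growth, and put $Y=y_p+1$. Test (4.2) with $A^{-1}\bar H$ on $(0,Y)$. Beyond $Y$, add the weight $e^{(Y^2-y^2)/4D_i}$ in each eigendirection. In the resulting weighted norms,
$$\|H'\|^2+\Lambda\|A^{-1/2}H\|^2=O(\|H\|\|H'\|+\|H\|^2).$$
So the zeros on the line are bounded, uniformly under the perturbations used below.

*Step 2: an extremal profile.* Consider all nondegenerate profiles with the given $S$ that satisfy (P1)–(P3) and have irrational $\lambda$. Consider their zeros on the line other than $\lambda$. Choose a profile that first minimizes their total multiplicity, then maximizes the number of distinct zeros, and then minimizes the sum of the kernel dimensions. Suppose that a zero $\Lambda_0=\lambda+i\omega$ with $\omega\ne0$ remains.

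For small $x>0$, add the two vectors $\sqrt\varkappa\,(\pm1,b)$, where $b=U_1'(x)/U_2'(x)$. At $\varkappa=0$ they do not affect the flow. By (P1), the direction $(1,b)$ is released near $y^a$, at a point analytic in $x$, and stays slack.

The direction $\mathbf n=(-1,b)$ is released at $x$. Near $y^b$, its gap is
$$G_0(y)+x\,G^1(x,y)-x^{2\lambda}G^2(x),$$
with $G^1,G^2$ analytic and $G^2(0)>0$. So it is caught at a point $y_c=Y_c(x,x^{2\lambda})\in(y_p,y^b)$. The function $Y_c$ is analytic at the origin, and its derivative in the second variable is nonzero.

For fixed $x$ and small $\varkappa>0$, the implicit function theorem gives a nondegenerate profile satisfying (P1)–(P3), analytic in $\varkappa$. Its exponent $\lambda(\varkappa)$ is irrational for all but countably many $\varkappa$. For those values, extremality forces $\Lambda_0$ to continue as a single zero on the new line, with the same multiplicity and kernel dimension. This zero is the mean of the nearby zeros, so it is analytic in $\varkappa$.

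Let $\mathbf l,\mathbf r$ be nonzero left and right null vectors of $\mathcal E(\Lambda_0)$. Constancy of the kernel dimension gives
$$F(x):=\mathbf l\,\frac d{d\varkappa}\Big|_0\mathcal E(\lambda(\varkappa)+i\omega;\varkappa)\,\mathbf r\ \in\ i\mathbb R\,\mathbf l\,\mathcal E'(\Lambda_0)\mathbf r.\tag{4.4}$$
Thus $F(x)$ lies in a real line independent of $x$.

*Step 3: an oscillating term.* We compute $F$ by variation of constants. The changes of $A$, of $\lambda$ and of the old events contribute analytic functions of $(x,y_c)$. The only other contribution is the new jump (4.3). To first order it equals
$$-\varkappa A(\infty)^{-1}\mathbf n\int_{(x,y_c)}(y/y_c)^{2\Lambda_0-2}\,\mathbf n\cdot dH',$$
where $H$ is the solution with data $\mathbf r$. Evaluate the lower endpoint of this integral by (4.2). We obtain
$$F(x)=F_0(x,x^{2\lambda})+x^{2i\omega}F_1(x,x^{2\lambda}),$$
with $F_0,F_1$ analytic. Up to a nonvanishing factor, $F_1$ is the product of $x^{2\lambda}$ and the two expressions
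$$\frac{\mathbf n\cdot A(0)^{-1}H(x)}x,\qquad\sum_i\mathbf l_iD_i^{-1}(\mathbf n\cdot\mathbf e_i)\,e^{-y_c^2/4D_i}\chi_i(y_c).$$

Neither expression vanishes identically. For the second, put $b=0$ and vary $y_c$. By (P3), both $\mathbf n\cdot\mathbf e_i$ are nonzero and $D_1\ne D_2$, so the two functions of $y_c$ are linearly independent.

If the first vanished, we would have $H_1/\Sigma_1=H_2/\Sigma_2$ near $0$. The function $\Sigma$ solves (4.2) with $\Lambda=\lambda+1$. Taylor expansion gives
$$\frac{H_1}{\Sigma_1}=C_1\Big(1+\frac{i\omega-1}{6A_{11}}y^2+\cdots\Big),\qquad\frac{H_2}{\Sigma_2}=C_2\Big(1+\frac{i\omega-1}{2A_{22}}y^2+\cdots\Big).$$
By (P3), equality forces $C_1=C_2=0$, that is, $H=0$.

Since $\lambda$ is irrational, the exponents $j+2\lambda l$ with $j,l\ge0$ are distinct. Compare terms in (4.4) at the lowest exponent that occurs in $F_1$. We find that $c_0+c_1x^{2i\omega}$ approaches a fixed real line as $x\to0$, with $c_1\ne0$. This is impossible. ∎

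We fix this profile from now on. Multiplying $S$ by $\mu/\varepsilon$, and both $N$ and $z$ by $\sqrt{\mu/\varepsilon}$, we may take $S$ as in (2.1).

### 4.3. Ancient solutions

For $h$ defined on $\{t\le t_1\}\setminus\{0\}$ and positive $r\ge\sqrt{-t_1}$, put
$$c_r(h)=\frac{h_2(-r^2,0)}{\Pi_{*2}(-r^2,0)},\qquad d_r(h)=r^{-\kappa}\sup_{r\le\rho\le4r,\ t\le t_1}|h-c_r(h)\Pi_*|,\qquad\|h\|=\sup_rd_r(h).$$
The denominator is nonzero because $q_2>0$. Note that $|c_{r'}-c_r|\le Cd_r$ for $r\le r'\le4r$. In what follows, $t_0$ and $t_1$ denote endpoints of time intervals.

**Proposition 4.3.** *(a) If $t_1=0$, every solution of (4.1) with $\|h\|<\infty$ is a multiple of $\Pi_*$.*

*(b) If $t_1=-1$, the solutions with $\|h\|<\infty$ and $c_1(h)=0$ form a finite-dimensional space $\mathcal V$. Its elements satisfy $d_r(h)\to0$ as $r\to\infty$, and*
$$|h|+\rho|h_z|+\rho^2|h_t|\le C\|h\|\rho^\kappa.$$

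*Proof.* Let $\mathcal D_sh=e^{-\kappa s}h(e^{2s}t,e^sz)$.

(a) Let $\mathcal Y$ be the space of complex solutions with $\sup\rho^{-\kappa}|h|<\infty$. By the Hölder estimate, $\mathcal D_s$ is a strongly continuous group of isometries on $\mathcal Y$. We use Beurling's argument [8].

Suppose that $\omega$ lies in the Fourier support of some orbit. Convolution in $s$ gives unit vectors $h_n$ whose orbits have Fourier support in $[\omega-\frac1n,\omega+\frac1n]$. By Bernstein's inequality, $\mathcal D_sh_n-e^{i\omega s}h_n\to0$. Dilate $h_n$ so that half its norm is attained on $\rho=1$, and pass to a local limit. This is a nonzero solution of (4.2)–(4.3) with $\Lambda=\lambda-i\omega/2$. Proposition 4.2 gives $\omega=0$. By Bernstein's inequality again, $\mathcal D_s$ is the identity on $\mathcal Y$.

If $\|h\|<\infty$, then $\mathcal D_sh-h\in\mathcal Y$. This difference is invariant, hence linear in $s$. Now (N) applies.

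(b) By (a) and compactness, there is $R$ such that $d_r(h)\le\frac12\|h\|$ for all solutions and all $r\ge R$. So the norm is attained for $r\le R$, and the unit ball of $\mathcal V$ is compact.

On $\mathcal V\oplus\mathbb R\Pi_*$, the maps $\mathcal D_s$ with $s\ge0$ form a continuous matrix semigroup. It fixes $\Pi_*$ and decays exponentially modulo $\Pi_*$, so it is bounded. Hence $|h|\le C\|h\|\rho^\kappa$. Moreover, $h$ is a finite sum of terms $(-t)^{1/2-\Lambda}\log^l(-t)H(y)$, with $H$ continuous and piecewise smooth. This gives the derivative bounds for bounded $y$. For large $y$ they follow from interior estimates for the heat equation. ∎

## 5. Finite time blow-up

Constants may now depend on the profile and on the parameters of the model. They do not depend on the small numbers $\delta$ and $T$ introduced below.

### 5.1. Solutions of the limit system near the profile

**Proposition 5.1.** *Let $\delta\to0$ along a sequence, with convergent times $-\infty\le t_0\le t_1$ and $-1\le t_1\le0$. On $\{t\le t_1\}\setminus\{0\}$, let $\Pi=\Pi_*+\delta h$ and $(g,m,E)$ satisfy (2.4). Assume that:*

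- *$h$ and $(g-g_*)/\delta$ are locally bounded, uniformly in $\delta$;*
- *for $t\ge t_0$, equation (2.5) holds and $\Pi_t,\Pi_{zz}\in L^2_{\rm loc}$;*
- *for $t\le t_0$, the function $h$ solves (4.1) and is locally Lipschitz, uniformly in $\delta$.*

*Then a subsequence of $h$ converges locally uniformly to a solution of (4.1).*

*Proof.* We work on a fixed compact set. For $t\le t_0$, the input rates differ from those of the profile by $O(\delta)$. By transversality, the taut indices there agree with those of the profile outside $C\delta$-neighbourhoods of the event curves.

*Step 1: relative energy.* A tilde denotes the difference from the profile. Thus $\tilde v=\delta h_z$, and $\tilde\sigma=\delta h_t=S\tilde v_z+N\dot{\tilde m}$. Since $\dot m_j\dot g_j=0$ almost everywhere,
$$\tfrac12\partial_t|\tilde v|^2+S\tilde v_z\cdot\tilde v_z+|\dot{\tilde m}|^2=\partial_z(\tilde\sigma\cdot\tilde v)-\dot m\cdot\dot g_*-\dot m_*\cdot\dot g.$$
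Multiply by $\phi^4$, where $\phi$ is a cut-off for a backward parabolic box of size $r$. We estimate the resulting terms in turn.

The term $-\dot m_j\dot g_{*j}$ is positive only where $g_{*j}\le C\delta$ and $\dot g_{*j}<0$. This set is a strip along a catch curve, of area at most $C\delta r^2$. In it, $\dot m_j=\dot{\tilde m}_j$.

Integrate the term $-\dot m_{*j}\dot g_j$ by parts in time. The final boundary term has the good sign. Off the catch curves we have $\ddot m_{*j}\le C\dot m_{*j}$. We also have $g_j\dot m_{*j}\le C\delta|\dot{\tilde m}_j|$, because $\dot m_j=0$ where $g_j>0$. A catch curve has $z$-extent $O(r^2)$ in the box, so the jumps contribute $O(\delta r^2)$.

The terms at $t_0$, if present, are $O(\delta^2)$. For the remaining cut-off terms use
$$\iint\phi^2|\tilde v|^2\le C\delta\iint\phi^2|\tilde v_z|+C\delta^2r.$$
Young's inequality now gives, on the box,
$$\sup_t\int|\tilde v|^2+\iint\big(|\tilde v_z|^2+|\dot{\tilde m}|^2\big)\le C\delta^2/r+C\delta r^2.\tag{5.1}$$
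The last term is absent away from the strips.

*Step 2: compactness.* On a sub-box of size $r'$,
$$\operatorname{osc}h\le C\delta^{-1}\sqrt{r'}\,\big(\sup_t\|\tilde v\|_{L^2_z}+\|\tilde\sigma\|_{L^2_{t,z}}\big).$$
So $h$ is uniformly Hölder continuous away from the catch curves.

Near a catch curve take $r=\delta^{1/3}$, so that (5.1) is $O(\delta^{5/3})$. Then $h$ has oscillation $O(\delta^{1/30})$ on boxes of size $\delta^{2/5}$. It therefore differs by $o(1)$ from its time mollification at scale $\epsilon=\delta^{4/5}$.

Let $\mathcal S$ be the union of the $C\delta$-strip and the set where some index that is taut in the profile has $g_j>0$. On the latter set $|\dot{\tilde m}|\ge c$. By (5.1), each time slab of length $\delta^{2/3}$ meets $\mathcal S$ in measure $O(\delta^{4/3})$.

Outside the strip,
$$d\Pi=A\,dE+\sum_{\rm taut}N_j\,dg_j.$$
Put $w=\tilde E/\delta$, normalized by a function of $z$ so that it is bounded. If $t_0$ lies in the region, choose the normalization that continues the $w$ of (4.1). On each side of the curve, $w$ is then $A^{-1}h+\eta$ plus a bounded function of $z$, with $|\eta|\le C1_{\mathcal S}$. Lemma 4.1 gives
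$$|\bar h^2|\le C\delta^{4/3}\epsilon^{-3/2}=C\delta^{2/15}.$$
So $h$ is within $o(1)$ of a uniformly Hölder function, and a subsequence converges.

*Step 3: the limit.* Fix $z\ne0$. Between events the slack gaps are positive and play no role. Apply Lemma 2.2(a),(c) to the taut indices on time windows of length $C\delta$. Their gaps are at most $C\delta$ times the oscillation of $h$ on such a window, hence $o(\delta)$. So $dw=A^{-1}dh$ in the limit.

On a short fixed window around an event, replace $h$ by a constant. By Lemma 2.2(a), this changes the increment of $w$ by at most $C\operatorname{osc}h$. The input is now that of the profile, and up to $o(\delta)$ only the slack gaps are perturbed. A release occurs at the unperturbed time. A catch is delayed by the perturbation of its gap divided by the closing rate. Shrinking the window gives (4.1).

There is no Dirac mass at $t_0$, because the limit $w$ is continuous in time with values in $L^1_{\rm loc}$. ∎

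### 5.2. The initial data

Choose unit vectors $n_j\in\mathbb R^d$ and masses $p_j>0$ such that
$$N_j=\sqrt{p_j}\,(n_j\cdot e_d)\,\iota^Tn_j.$$
In the incompressible case take $n_j=(\iota N_j/|N_j|+e_d)/\sqrt2$. In the compressible case take $n_j=\iota N_j/|N_j|$. Each $p_j$ is a fixed multiple of $\mu$. We choose $\mu_0$ so that $\sum p_j<1$ for $\mu<\mu_0$. This is the only restriction on $\mu$.

We start the flow at time $-T$. For $\xi\in\mathcal V$ with $\|\xi\|\le3\delta$, put
$$\Pi^\xi=\Pi_*+T^{\kappa/2}\xi(t/T,z/\sqrt T),\qquad t\le-T.$$
For small $\delta$, problem (2.4) with this input has a solution $g^\xi$ that vanishes for small $|y|$. It satisfies $|g^\xi-g_*|\le C\delta\rho^\kappa$. Mollify $\Pi^\xi$ and $g^\xi$ in $z$ at scale $T$, keeping their names.

Let $r_0=T^{1/4}$. Let $\phi_0$ be an even cut-off, equal to $1$ for $|z|\le8r_0$ and to $0$ for $|z|\ge9r_0$. At time $-T$ set
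$$v=\phi_0\,\partial_z\Pi^\xi,\qquad J=1,\qquad\psi=\Big(1-\phi_0\sum p_j\Big)\psi_\infty+\phi_0\sum p_j\psi_j.\tag{5.2}$$
Here $\psi_j$ is the probability density formed by two equal smooth radial bumps of radius $T$, centred at
$$\pm\big(e^{-g_j^\xi/\sqrt{p_j}}-2T\big)n_j.$$

These data are smooth, symmetric and continuous in $\xi$, and $f>0$. Since $\mathcal H\le C|\log T|$, their energy is $O(r_0^{1-4\lambda})$.

For $t\ge-T$, define $\Pi$ by $\Pi_t=\sigma$ and $\Pi_z=v$. Choose the constant so that $\Pi$ continues $\Pi^\xi$ on $|z|\le8r_0$. For $-T\le t_1<0$, let
$$D(t_1)=\sup_{\sqrt{-t_1}\le r\le r_0}\frac{d_r(\Pi)}{c_r(\Pi)},\qquad a_r=c_r(\Pi)r^\kappa,\qquad\Pi^{(r)}=a_r^{-1}\Pi(r^2t,rz).$$
We set $D=\infty$ if some $c_r\le0$. If $D(t_1)\le2\delta$, then $c_r$ changes by a factor $1+O(\delta)$ between comparable scales. So, for small $\delta$ and $T$,
$$r^{1-\lambda}\le a_r\le r^{1/2}.\tag{5.3}$$

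### 5.3. The fast flow limit

**Proposition 5.2.** *Fix a small $\delta$, and let $T\to0$ along a sequence. Suppose that the solutions with data (5.2) are smooth on $[-T,t_1]$ and satisfy $D(t_1)\le2\delta$. Let $\sqrt{-t_1}\le r\le r_0$.*

*If $r/\sqrt T\to\infty$, then $d_r(\Pi)/c_r(\Pi)\to0$.*

*If $r/\sqrt T$ is bounded, then a subsequence of $\Pi^{(r)}$ converges locally uniformly. The limit satisfies the hypotheses of Proposition 5.1, with bounds independent of $\delta$.*

*Proof.* For each $z$ we divide $[-T,t_1]$ into *stages*. If $|z|\le\sqrt T$, cut at those times $-4^{-i}T$ that do not exceed $-z^2$. The stage starting at $-r^2$ is said to have scale $r$. If $|z|>\sqrt T$, there is one stage, of scale $\min(|z|,r_0)$. In Steps 1–3, $r$ denotes any such scale.

Put $E=\int V\,dt$, and let $F$ be the deformation gradient. Let $\|\cdot\|_{\rm var}$ be the $\frac43$-variation in time on a stage. We make the bootstrap assumptions
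$$|F-\mathrm{Id}|\le\tfrac12,\qquad\|E\|_{\rm var}\le Ma_r\quad\text{on all stages}.\tag{5.4}$$
We will improve them for a large constant $M$. The terms $o(\cdot)$ below are uniform in $z$ and in the stage.

*Step 1: energy.* By (2.1) and (2.2),
$$\tfrac12\partial_t|v|^2+J(SV\cdot V+\mathcal I+\mathcal H_t)=\partial_z(\sigma\cdot v)+O(|V|).$$
Take a box of size comparable to $r\le r_0/8$ on which $\rho\asymp r$. There $|\Pi|\le Ca_r$. Multiply by $\phi^4$, and treat the terms containing $v=\Pi_z$ as in the proof of (5.1).

Integration by parts produces the terms $r^{-2}\phi^3\mathcal H$ and $\phi^4|V|\mathcal H$. By the last inequality of (2.2), they are absorbed up to a total error $Cr|\log r|$. This error and the initial terms are at most $Ca_r^2/r$. Therefore
$$\iint\big(|\Pi_t|^2+|\Pi_{zz}|^2\big)\le Ca_r^2/r.\tag{5.5}$$
For $r\ge r_0/8$, the same bound holds on the whole circle; take $\phi=1$.

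The parabolic Sobolev–Poincaré inequality gives
$$|\Pi(t,z)-\Pi(t',z)|\le C|t-t'|^{1/4}\|(\Pi_t,\Pi_{zz})\|_{L^2},\tag{5.6}$$
where the norm is taken over the part of the box between $t'$ and $t$. Hölder's inequality then yields $\|\Pi\|_{\rm var}\le Ca_r$, with $C$ independent of $M$.

*Step 2: one dumbbell.* Let $\Delta$ denote the increment over $[t',t]$ within a stage. We have
$$F(t)F(t')^{-1}=\mathrm{Id}+\iota\Big(\int_{t'}^t\frac J{J(t')}\,dE\Big)\otimes e_d=\mathrm{Id}+\iota\Delta E\otimes e_d+O(M^2a_r^2).$$
The error vanishes in the incompressible case. In the compressible case $J=e^{E_2}$, and the bound is Young's estimate for Stieltjes integrals [24].

Put $\mathsf B=\sqrt2\int F^{-1}dW$, and let $\omega$ be its oscillation on the stage. By (2.3),
$$d(F^{-1}R)=-F^{-1}R\,d\ell+d\mathsf B.$$
Since $\ell$ is increasing, integration by parts gives
$$R(t)=e^{-\Delta\ell}F(t)F(t')^{-1}R(t')+O(\omega).\tag{5.7}$$
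While $|R|\le1-r$, the process $\ell$ gains at most $Cr$ during the stage. Apply (5.7) up to the last time at which $|R|\ge1-r$. If $\omega$ is below a small constant, we get
$$\Delta\ell\le C(Ma_r+\omega+r).$$
In general, cut the stage each time $\mathsf B$ has moved by that constant. The number of extra pieces has a geometric tail with ratio $Ce^{-c/r^2}$. Hence $(\mathbb E|\Delta\ell|^2)^{1/2}\le CMa_r$.

Label each path by the term of (5.2) from which it starts. Call it *good* if $\omega\le r^{1-\lambda/2}$ on every stage. For a path starting from $\psi_\infty$, require also that $|R(-T)|\le1-1/|\log T|$.

Bad paths have probability $o(1)$, so they contribute $o(a_r)$ to $\int|\tau|\,dt$. On good paths $\omega=o(a_r)$, by (5.3). Summing (5.7) over the stages gives $R(t)=R(-T)+O(MT^{1/8})$. In particular, good paths starting from $\psi_\infty$ have $\Delta\ell=o(a_r)$.

A good path of the $j$-th family has $R=\pm n_j+o(1)$. Put $\bar g_j=-\sqrt{p_j}\log|R|\ge0$. Then (5.7) gives
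$$\Delta\bar g_j=\sqrt{p_j}\,\Delta\ell-N_j\cdot\Delta E+o(a_r).$$
Apart from $O(r)$, the process $\ell$ grows only where $\bar g_j=O(r)$. Consequently
$$\sqrt{p_j}\,\Delta\ell=\Big(\max_{[t',t]}N_j\cdot\big(E-E(t')\big)-\bar g_j(t')\Big)_++o(a_r).\tag{5.8}$$

*Step 3: the hysteresis law.* Define $(g,m)$ from $E$ by scalar reflections, starting from $g^\xi(-T)$. That is, impose all of (2.4) except its first equation. Then $\Delta m_j$ is given by (5.8), with $g_j$ in place of $\bar g_j$ and without error.

Suppose that $\bar g_j-g_j=o(a_r)$ on all good paths at the start of a stage. This holds on the first stage. By (2.3) and (5.8), throughout the stage,
$$\Delta\Pi=S\Delta E+\phi_0N\Delta m+o(a_r).\tag{5.9}$$
The pressure contributes only $O(r^2)$.

We must check that the errors do not accumulate. Call a stage *central* if $|z|\le\frac14\min(y_1,1)\,r$. On such a stage all indices of the profile are taut, with tensions bounded below. Assume inductively that $|g|\le C\delta a_r$ at its start.

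Apply Lemma 2.2(a),(c) to (5.9). At the end of the stage, $|g|\le C\delta a_r$, with a constant independent of the previous one. Moreover, every $m_j$ gains at least $ca_r$. This exceeds the initial difference between $\bar g_j$ and $g_j$. By (5.8), both gaps therefore forget their initial values. Their final difference is only the error made in this stage, which closes the induction.

For each $z$ there are boundedly many other stages. Hence (5.9) holds on all stages. By Lemma 2.2(a),
$$|g-c_r(\Pi)g_*|\le C\delta a_r\qquad\text{for }|z|\le r_0.\tag{5.10}$$

Now apply Lemma 2.2(b) to (5.9), with the matrix $\sqrt{\phi_0}\,N$. It gives $\int|\tau|\,dt\le Ca_r$ on every stage. Together with Step 1, this yields $\|E\|_{\rm var}\le Ca_r$, with $C$ independent of $M$. Summing over the stages gives $F-\mathrm{Id}=o(1)$. This improves (5.4).

*Step 4: the limit.* Let $r$ be the scale in the statement. Suppose that $r/\sqrt T\to\infty$. By (5.6), $\Pi$ changes by $o(a_r)$ after time $-T$ in the region $\rho\asymp r$, and so does $\Pi_*$. The first assertion now follows from Proposition 4.3(b).

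Suppose that $r/\sqrt T$ is bounded. Pass to a subsequence along which $\xi$, $t_1/r^2$ and $-T/r^2$ converge. Call the last limit $t_0\in[-\infty,0)$. By (5.5), $\Pi^{(r)}$ converges locally uniformly along a further subsequence.

Fix $z$. By (5.9) and Lemma 2.2(a), the rescaled gaps are precompact, and every limit solves (2.4) and satisfies (5.10). If $t_0$ is finite, the limit is determined by its initial value.

If $t_0=-\infty$, consider a central stage. Every $m_j$ increases on each subinterval of relative length $C\delta$. By Lemma 2.2(d), two limits approach each other by a factor $q^{c/\delta}$ per stage. Toward the past, their bound grows by a factor at most $2$ per stage. For small $\delta$ they therefore coincide.

So $g$ and the increments of $E$ converge boundedly for every $z$. Since $\Pi_{zz}=JE_t$ and $J\to1$ uniformly, the limit satisfies (2.5). ∎

### 5.4. The degree argument

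Since $\mathcal V$ is finite-dimensional, for large $R$ there is a bounded linear map
$$\mathsf P:C(\{t\le-1,\ \rho\le R\})\to\mathcal V$$
that is the identity on $\mathcal V$. Put
$$X(t_1,\xi)=\mathsf P\big(\Pi^{(r_1)}-\Pi_*\big),\qquad r_1=\sqrt{-t_1}.$$

**Lemma 5.3.** *Let $\delta$ be small enough, and then let $T$ be small enough. If the solution is smooth on $[-T,t_1]$, $D(t_1)\le2\delta$ and $X(t_1,\xi)=0$, then $D(t_1)<\delta$.*

*Proof.* Otherwise there are a sequence $\delta\to0$ and, for each $\delta$, counterexamples with $T\to0$. In each one choose $r$ with $d_r(\Pi)\ge\delta c_r(\Pi)$.

First let $T\to0$ and apply Proposition 5.2; its first alternative is excluded by the choice of $r$. Then let $\delta\to0$ and apply Proposition 5.1. The functions $(\Pi^{(r)}-\Pi_*)/\delta$ yield a solution $h$ of (4.1) with $1\le\|h\|\le2$.

If $r_1/r$ tends to $0$ in this double limit, then $h$ contradicts Proposition 4.3(a). Otherwise rescale at $r_1$ instead of $r$. We obtain a nonzero $h\in\mathcal V$ with $\mathsf Ph=0$, which is again a contradiction. ∎

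**The proof of Theorems 1.1 and 1.2.** Fix $\delta$ and $T$ as in Lemma 5.3. Take $T$ so small that both $T$ and the energy of (5.2) are at most $\epsilon_0$. Suppose that all solutions with $\|\xi\|\le3\delta$ are smooth on $[-T,0]$.

By Lemma 2.1, $X$ is continuous on the relatively open set
$$\mathcal O=\{(t_1,\xi):-T\le t_1<0,\ \|\xi\|<3\delta,\ D(t_1)<2\delta\}.$$
The function $D$ is nondecreasing in $t_1$. At the initial time, as $T\to0$,
$$D(-T)=(1+O(\delta))\|\xi\|+o(1),\qquad X(-T,\xi)=\xi+o(1).$$
So $X(-T,\cdot)$ has Brouwer degree $1$ on the initial slice of $\mathcal O$.

By Lemma 5.3, the zeros of $X$ over any compact time interval form a compact subset of $\mathcal O$. Homotopy invariance of the degree gives, for each $t_1<0$, a parameter $\xi$ with $D(t_1)\le\delta$. The sets of such parameters are compact and nested. Hence a single $\xi$ satisfies $D(t_1)\le\delta$ for all $t_1<0$.

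Choose $z_*\in(0,1]$ with $\Pi_*(-1,z_*)\ne\Pi_*(-1,0)$. Since $\delta$ is small, (5.3) gives
$$\|v(-r^2)\|_{L^\infty}\ge\frac{|\Pi(-r^2,z_*r)-\Pi(-r^2,0)|}{z_*r}\ge\frac{c\,a_r}r\ge c\,r^{-\lambda}.$$
Letting $r\to0$ contradicts smoothness at $t=0$.

Therefore some datum (5.2) has lifespan at most $T$. The divergence of $\int\|\nabla u\|_{L^\infty}^2dt$ follows from Lemma 2.1. ∎
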